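\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{parag}[theorem]{}
\newtheorem{example}[theorem]{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sw}{\operatorname{Sw}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\kk}[1]{\bk^{[#1]}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Hcal}{\mathcal{H}}
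\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Rational fibers and lines]{Rational fibers of polynomials and the classification of lines in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 14R10. Secondary: 14G17, 14M20, 13F20}
\keywords{Generally rational polynomial, pseudo field generator, exotic line,
positive characteristic, purely inseparable extension.}

\begin{abstract}
Let $\bk$ be an algebraically closed field and $F\in\bk[X,Y]$.
Daigle proved that if almost all the curves $F=\lambda$ are rational, then $\bk(X,Y)$ is
purely inseparable over $\bk(F,G)$ for some $G$.
We show that $t+2$ rational fibers suffice, where $t$ is the number of dicriticals of $F$.
In characteristic $p>0$ we show that one fiber suffices if it is an affine line,
and that all fibers are then affine lines.
We also prove the conjectured classification of lines in the plane: each one comes from a
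coordinate line by automorphisms and substitutions $X\mapsto X^p$.
\end{abstract}

\maketitle

\section{Definitions and statements of results}

In this paper $\bk$ is an algebraically closed field, $\kk n$ is a polynomial ring in $n$ variables
over $\bk$, $A=\kk2$ and $K=\Frac A$. A \emph{coordinate system} of $A$ is a pair $(x,y)$ with $A=\bk[x,y]$.
The words ``almost all'' allow finitely many exceptions.

\begin{definition}
Let $F\in A\setminus\bk$.
\begin{enumerate}
\item $F$ is a \emph{rational curve} if it is irreducible and $\Frac(A/(F))$ is purely transcendental
over $\bk$. A rational curve with one place at infinity is a \emph{polynomial curve}.
$F$ is a \emph{line} if $A/(F)=\kk1$, and a \emph{variable} if it belongs to a coordinate system.
\item $F$ is \emph{generally rational} if $F-\lambda$ is a rational curve for almost all $\lambda\in\bk$.
\item $F$ is a \emph{pseudo field generator} if $K$ is purely inseparable over $\bk(F,G)$ for some $G\in K$.
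\item The \emph{dicriticals} of $F$ are the valuation rings of $K$ which contain $\bk(F)$ but not $A$.
We write $t$ for their number, and $n_\lambda$ for the number of irreducible components of
$V(F-\lambda)\subset\Spec A$.
\end{enumerate}
\end{definition}

The main theorem of Daigle's paper \cite[1.5]{Dai13} is the equivalence of (b) and (c) below.
Our first result reduces its hypothesis to an explicit finite number of fibers.

\begin{theorem}\label{finite}
For $F\in A\setminus\bk$, the following are equivalent:
\begin{enumerate}
\item[(a)] $F-\lambda$ is a rational curve for at least $t+2$ values of $\lambda\in\bk$;
\item[(b)] $F$ is generally rational;
\item[(c)] $F$ is a pseudo field generator, and $F\notin A^p$ in case $\Char\bk=p>0$.
\end{enumerate}
More precisely, if almost all $F-\lambda$ are irreducible of geometric genus $g>0$, then the number
$\rho$ of rational curves among the $F-\lambda$ satisfies
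\[
(\rho-2)\,g\ \le\ t-1-\sum_{\lambda\in\bk}(n_\lambda-1).
\]
\end{theorem}

In characteristic zero every line is a variable \cite{AM,Suz}. In characteristic $p$ there are
other lines, called \emph{exotic}, and it has been an open question whether their translates are
lines (see \cite{Gan11} and the discussion after \cite[1.13]{Dai13}).
Our main result answers this question. It shows that a single fiber, if it is a line,
gives a strong form of \ref{finite}(c).

\begin{theorem}\label{translates}
Let $\Char\bk=p>0$. For $F\in A$, the following are equivalent:
\begin{enumerate}
\item[(a)] $F$ is a line;
\item[(b)] $F-\lambda$ is a line for every $\lambda\in\bk$;
\item[(c)] $F\notin A^p$, and $A^{p^m}[F]=\bk[F,G]$ for some $m\ge0$ and $G\in A$.
\end{enumerate}
\end{theorem}

The equivalence of (b) and (c) is due to Ganong (\cite{Gan11}; see \cite[1.13]{Dai13}).
What is new is that (a) implies them. The proof also determines all lines.

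\begin{theorem}\label{classification}
Let $\Char\bk=p>0$.
\begin{enumerate}
\item[(a)] If $F$ is a line in $A$, then $F=y+H^p$ for some coordinate system $(x,y)$ and some $H\in A$.
Moreover $A^p[F]=\bk[x^p,y]$, and $F$ is a line in this ring.
\item[(b)] The set of lines in $\bk[X,Y]$ is the smallest set which contains $Y$,
is stable under $\bk$-automorphisms, and contains $\Phi(X^p,Y)$ whenever it contains $\Phi$ and
$\partial\Phi/\partial Y\in\bk^*$.
\end{enumerate}
\end{theorem}

Along the way we extend the Jung--van der Kulk theorem to finite purely inseparable
endomorphisms of the plane.

\begin{theorem}\label{tower}
Let $\Char\bk=p>0$ and $A^{p^n}\subseteq B\subseteq A$, where $B=\kk2$.
There is a chain $A=A_0\supset A_1\supset\dots\supset A_m=B$ such that, for each $i<m$,
$A_i=\bk[x_i,y_i]$ and $A_{i+1}=\bk[x_i^p,y_i]$ for suitable $x_i,y_i$.
\end{theorem}

Abhyankar and Moh \cite{AM} proved that if two nonconstant polynomials generate $\bk[T]$ and their degrees
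are not both divisible by $p$, then one degree divides the other. Without the restriction on the degrees, we have:

\begin{corollary}\label{degrees}
Let $\Char\bk=p>0$ and $\bk[x(T),y(T)]=\bk[T]$, where $x(T)$ and $y(T)$ have degrees $d_1,d_2>0$.
Then $d_1/\gcd(d_1,d_2)$ or $d_2/\gcd(d_1,d_2)$ equals $p^e$ for some $e\ge0$.
\end{corollary}

\section*{Remarks and examples}

\noindent{\bf Rational fibers.}
For $\Char\bk=0$ and $F$ with one place at infinity, the bound $\rho\le2$ of \ref{finite} is a theorem
of Assi \cite{Assi}. If $\Char\bk\ne2,3$ then $Y^2-X^3+3X$ has $t=1$ and exactly two rational fibers,
so $t+2$ cannot be replaced by $t+1$. We do not claim that $t+2$ is optimal for each $t$.
However, the next example shows that in every positive characteristic the bound must grow linearly with $t$.

\begin{example}\label{many}
Let $\Char\bk=p>0$, let $q>1$ be a power of $p$, and put $h=X^{(p+1)q}-X^{p+1}$.
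By Hensel's lemma at the roots of $h$, there is $z\in\bk[X]$ with $\deg z<\deg h$ and
$z^p-z\equiv X \pmod h$. Let
\[
F=h^{p-1}Y^p-Y+(z^p-z-X)/h .
\]
With $Z=z+hY$, the equation $F=\lambda$ reads $Z^p-Z=X+\lambda h$. A translation of $Z$ by an element of $\bk[X]$
turns it into
\[
Z^p-Z=X+(\lambda^{1/q}-\lambda)X^{p+1}.
\]
So every $F-\lambda$ is irreducible, of genus $0$ if $\lambda^q=\lambda$ and of genus $p(p-1)/2$ otherwise.
Thus $F$ has exactly $q$ rational fibers, while $t\le\deg F\le p^2q$.
\end{example}

The rational fibers in \ref{many} are nonsingular, and $Y^2-X^3$ is not generally rational if $p\ge5$.
So one nonsingular rational fiber, or one fiber which is a polynomial curve, does not imply \ref{finite}(c).

\medskip
\noindent{\bf Lines.}
Exotic lines go back to Segre and Nagata. For instance, two substitutions as in \ref{classification}(b) transform
the variable $X+Y^{p(p+1)}+Y$ into an exotic line.
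The conjecture that automorphisms and relative Frobenius maps produce all lines is recorded in
\cite{Gan85}, where it is attributed to several people independently; see also \cite{Moh}.
The case $A^p\subseteq B$ of \ref{tower} is Ganong's theorem \cite{Gan82}, and
the structure of such extensions in general was studied in \cite{Dai94}.
Daigle \cite{Dai90} showed that if a polynomial curve of nonprincipal bidegree can be moved into $\bk[X^p,Y]$,
then a linear or triangular automorphism suffices; this should be compared with \ref{normalform}.
We shall use the following result of his.

\begin{theorem}[\cite{Dai96}; see {\cite[1.12]{Dai13}}]\label{pencils}
Let $\Char\bk=p>0$ and $F\in A$. Almost all $F-\lambda$ are polynomial curves if and only if
$F\notin A^p$ and $A^{p^n}\subseteq\bk[F,G]$ for some $G\in A$ and $n\ge0$.
\end{theorem}

\noindent{\bf Method.}
The proof of \ref{translates} has three steps. First, an Euler characteristic count, like those of
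Suzuki \cite{Suz} and Zaidenberg--Lin \cite{ZL} over $\mathbb C$, shows that the pencil of a line has tame monodromy.
Since the dicritical is purely inseparable \cite{Gan79}, this forces the general fiber to be rational (\ref{linerational}).
Second, by counting the zeros of the vector field tangent to the fibers, in the manner of the Noether--Fano method,
we find coordinates with $F\in\bk[x^p,y]$ (\ref{normalform}). Third, we descend to $\bk[x^p,y]$ and use induction.

\section{Preliminaries to the proofs}

Cohomology is \'etale, with coefficients in $\Ql$ for a prime $\ell\neq\Char\bk$. We omit Tate twists and write $b_i$
for Betti numbers.

\begin{parag}\label{model}
Suppose that some $F-\lambda$ is irreducible. Then almost all are \cite[2.1]{Dai13}.
A \emph{model} of $F$ is a morphism $f:S\to\proj^1$ extending $F$, where $S$ is obtained from $\proj^2$ by
successively blowing up points outside $\aff^2$. The boundary $\Delta=S\setminus\aff^2$ is a tree of projective lines
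with normal crossings. Its components form a basis of the unimodular lattice $\Pic S$, and the
horizontal ones correspond to the dicriticals. The fibers $S_z=f^{-1}(z)$ are connected.

In characteristic $p$, the normalization of $S$ in $K(F^{1/p^n})$ is universally homeomorphic to $S$,
and for large $n$ its generic fiber is smooth over $\bk(F^{1/p^n})$.
So, in any characteristic, the geometric generic fiber $S_{\bar\eta}$ and almost all closed fibers
are unibranch curves of the same geometric genus $g$. They have the same cohomology as their normalizations.
\end{parag}

Part (c) of the next lemma is a form of the Ogg--Shafarevich count. Its case $g=0$ is \cite[1.11]{Dai13}.

\begin{lemma}\label{euler}
In the situation of \ref{model}, let $\Hcal=R^1f_*\Ql$ and $\delta_\lambda=2g-b_1(S_\lambda)$ for $\lambda\in\bk$.
\begin{enumerate}
\item[(a)] $\delta_\lambda\ge0$, and if $\delta_\lambda=0$ then $\Hcal$ is lisse at $\lambda$.
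\item[(b)] If $F-\lambda$ is a rational curve then $\delta_\lambda\ge g$.
\item[(c)] Writing $\Sw_z$ for the Swan conductor at $z$, we have
\[
2g+t-1=\sum_{\lambda\in\bk}(n_\lambda-1)+\sum_{\lambda\in\bk}\delta_\lambda+\sum_{z\in\proj^1}\Sw_z\Hcal .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $f_*\Ql=\Ql$ and $H^1(S)=0$, and $H^2(\proj^1)\to H^2(S)$ is injective.
The Leray spectral sequence gives $H^0(\proj^1,\Hcal)=0$. So $\Hcal$ has no nonzero section with finite support,
which means that the specialization maps $H^1(S_\lambda)\to H^1(S_{\bar\eta})$ are injective. This proves (a).

In case (b), the normalization of $(S_\lambda)_{\rm red}$ is a disjoint union of projective lines.
It has the same $H^2$ as $S_\lambda$, so the cup product vanishes on $H^1(S_\lambda)$.
Thus $H^1(S_\lambda)$ is a totally isotropic subspace of the symplectic space $H^1(S_{\bar\eta})$,
and $b_1(S_\lambda)\le g$.

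The Grothendieck--Ogg--Shafarevich formula \cite{Ray} states that a constructible sheaf $\mathcal G$
of generic rank $m$ on $\proj^1$ has Euler characteristic
$2m-\sum_z(m-\dim\mathcal G_z+\Sw_z\mathcal G)$.
The sheaf $R^2f_*\Ql$ is generically constant of rank one, and the dimension of its stalk at $z$ is
the number $c_z$ of components of $S_z$. Also $b_1(S_\infty)=0$, because $S_\infty\subseteq\Delta$. Hence
\[
2+b_2(S)=\chi(S)=2-\Big(2g-\sum_\lambda\delta_\lambda-\sum_z\Sw_z\Hcal\Big)+2+\sum_z(c_z-1).
\]
Counting the components of $\Delta$ gives $b_2(S)=t+c_\infty+\sum_\lambda(c_\lambda-n_\lambda)$, and (c) follows.
\end{proof}

\begin{parag}\label{blocks}
Let $P_1$ be a nonsingular point of a surface, $E_0$ a curve through $P_1$ which is nonsingular there,
and $C\ne E_0$ an integral curve with exactly one branch at $P_1$. Write $\ord_C$ for the order along this branch.
For $i\ge1$, let $E_i$ be the exceptional curve of the blowing-up of $P_i$, and let $P_{i+1}$ be the point where
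$C$ meets $E_i$ (strict transforms keep their names). Put
\[
\mu_i=(C\cdot E_i)_{P_{i+1}}\qquad(i\ge0).
\]
Then $\mu_0\ge\mu_1\ge\cdots$, and for $i\ge1$, $\mu_i$ is the multiplicity of $C$ at $P_i$.
We call $P_i$ \emph{free}, and put $\epsilon_i=1$, if it lies on only one of $E_0,\dots,E_{i-1}$.
Otherwise $\epsilon_i=0$. A \emph{block} is an interval of integers $[b,e]$ such that
$P_b$ is free and $P_{e+1}$ is the next free point.

Choose parameters $(u,w)$ at a free point $P_b$, with $E_{b-1}=\{u=0\}$ and $\ord_Cw=\mu_b$.
The pair of orders of the parameters is $(\mu_{b-1},\mu_b)$. As long as the orders are different,
a blowing-up leads to the origin of a monomial chart and subtracts the smaller order from the larger.
When they are equal, one more blowing-up ends the block. This is Euclid's algorithm, so
\begin{equation}\label{euclid}
\mu_e=\gcd(\mu_{b-1},\mu_b),\qquad \sum_{i=b}^e\mu_i^2=\mu_{b-1}\mu_b,\qquad
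b=e\iff\mu_b=\mu_{b-1}.
\end{equation}
Moreover, $E_e$ defines the monomial valuation with values $\mu_{b-1}/\mu_e$ on $u$ and $\mu_b/\mu_e$ on $w$.
It also follows that $\mu_{b-1}$ divides $\mu_0$, and that $\mu_i\le\mu_0/2$ whenever $\epsilon_i=0$.
\end{parag}

The next lemma is essentially Ganong's theorem \cite{Gan79}. We include a proof because we need the model it constructs.

\begin{lemma}\label{oneplace}
Let $\Char\bk=p>0$ and let $F\in A$ be irreducible with one place at infinity.
Then $F$ has a model in which $S_0$ is the closure $C$ of $V(F)$ and $\Delta$ has only one horizontal
component $E$. The map $E\to\proj^1$ is purely inseparable.
\end{lemma}

\begin{proof}
Apply \ref{blocks} to $C\subset\proj^2$ and the line at infinity $E_0$. After $i$ blowings-up,
$C$ has self-intersection $\sigma_i=\mu_0^2-\mu_1^2-\dots-\mu_i^2$.
Suppose that $[b,e]$ is a block and $\sigma_{b-1}$ is a positive multiple of $\mu_{b-1}^2$.
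By \eqref{euclid}, $\sigma_e$ is a nonnegative multiple of $\mu_e^2$, and it can be zero only if $b=e$.
Hence there is a block $[r,r]$ with $\sigma_r=0$. Let $S$ be the surface obtained after $r$ blowings-up,
$E=E_r$ and $d=\mu_r$. Then $E$ is the only component of $\Delta$ which meets $C$, and
$E$ meets the rest of $\Delta$ in a single point.

Write $\div F=C-W$, and $W=W_+-W_-$ with $W_+$, $W_-$ effective and without common component.
Since $W\cdot C=C^2=0$, the curve $E$ does not occur in $W$, so $W$ is disjoint from $C$.
Then $W\cdot W_-=C\cdot W_-=0$, so $W_-^2\ge0$. But $W_-$ is exceptional over $\proj^2$, and therefore $W_-=0$.
So $F$ is a morphism on $S$, with $S_0=C$ and $S_\infty=W$, and $E$ is the only horizontal component of $\Delta$.
The function $F|_E$ has one zero and one pole, so it is the $d$-th power of a coordinate on $E$.

It remains to show that the prime-to-$p$ part $m$ of $d$ is $1$.
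All the numbers $W\cdot E_i$ are divisible by $d$, so by unimodularity the coefficients of $W$ are too.
The normalization of $S$ in $K(F^{1/m})$ is thus \'etale of degree $m$ over $S\setminus C$.
The support of $W$ is simply connected, so its preimage has $m$ connected components.
This preimage is a fiber of $F^{1/m}$, whose general fibers are isomorphic to fibers of $f$.
By Stein factorization it is connected. So $m=1$.
\end{proof}

\begin{lemma}\label{kummer}
Let $\Char\bk=p>0$, let $F$ be a line, and let $s^N=F$ with $p\nmid N$.
Every divisorial valuation $v'$ of $K(s)$ with $v'(s)>0$ has a rational residue field.
\end{lemma}

\begin{proof}
We keep the notation of the preceding proof. The restriction of $v'$ to $K$ is equivalent to the valuation $v$
of a rational curve $R$. Either $R=C$, or $R$ is the last exceptional curve obtained by blowing up
the successive centers of $v$, starting from a point of $C$.
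Let $N'=\gcd(N,v(F))$ and write $F=\pi^{N'}\eta$ with $\pi\in K$ and $v(\eta)=0$.
The extension $K(\eta^{1/N'})/K$ is unramified at $v$, and $K(s)$ is totally ramified over it.
So the residue field of $v'$ is $\bk(R)(\bar\eta^{1/N'})$. If $R=C$ then $N'=1$ and we are done.

Otherwise, this field defines a Kummer cover of $R\cong\proj^1$, branched only at points where $R$ meets other components
of $\div F$. If there are at most two such points, the cover is rational.
Since $C\cap\aff^2$ is nonsingular, $\div F$ has normal crossings at the last center of $v$,
unless that center is some $P_i$ with $i>r$.
The curve $E_i$ meets $C\cup E_0\cup\dots\cup E_{i-1}$ in $2-\epsilon_i+\epsilon_{i+1}$ points.
So only the case $R=E_e$ remains, where $[b,e]$ is a block and $r<b<e$.

Take $(u,w)$ as in \ref{blocks}, and put $n=v(u)=\mu_{b-1}/\mu_e$ and $a=v(w)=\mu_b/\mu_e$.
Then $\bk(R)=\bk(\xi)$, where $\xi$ is the residue of $w^n/u^a$.
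Since $n$ divides $\mu_r=d$, it is a power of $p$.
At $P_b$ we have $F=u^\alpha\gamma$, where $\gamma$ is an equation of $C$.
As $\gamma$ is analytically irreducible, its initial form for $v$ is $c_0(w^n-cu^a)^{\mu_e}$, with $c_0,c\in\bk^*$.
Hence $v(F)=n(\alpha+\mu_b)$. Since $N'$ is prime to $n$, it divides $\alpha+\mu_b$, and we may take
$\eta=\gamma/u^{\mu_b}$. Then $\bar\eta=c_0(\xi-c)^{\mu_e}$, and the cover again has at most two branch points.
\end{proof}

In the situation of \ref{blocks}, let $\Theta_i$ be the module of germs of vector fields at $P_i$ which are tangent to
those of $E_0,\dots,E_{i-1}$ that contain $P_i$. It is free of rank two. For $\theta\in\Theta_i$,
let $\zeta(\theta)$ be the colength of the ideal generated by the coefficients of $\theta$ in a basis of $\Theta_i$.
The following is a logarithmic version of van den Essen's formula \cite{vdE}.

\begin{lemma}\label{fields}
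Let $\theta_i\in\Theta_i$ with $\zeta(\theta_i)<\infty$, and let $u_i$ be an equation of $E_i$ at $P_{i+1}$.
There are $l_i\in\mathbb Z$ and $\theta_{i+1}\in\Theta_{i+1}$ such that
\[
\theta_i=u_i^{l_i}\theta_{i+1}\qquad\text{and}\qquad
\zeta(\theta_i)\ge l_i(l_i+\epsilon_i)+\zeta(\theta_{i+1}).
\]
\end{lemma}

\begin{proof}
Choose parameters $(u,w)$ at $P_i$ with $\ord_Cw\le\ord_Cu$, such that $E_0\cup\dots\cup E_{i-1}$ is given by $u=0$ if
$\epsilon_i=1$, and by $uw=0$ if $\epsilon_i=0$. Then
$\theta_i=\alpha\,u\partial_u+\beta\,w^{1-\epsilon_i}\partial_w$, and $\zeta(\theta_i)$ is the colength of $(\alpha,\beta)$.
The point $P_{i+1}$ lies in the chart $(u/w,w)$. So we may take $u_i=w$, and
$u\partial_u$, $w\partial_w$ form a basis of $\Theta_{i+1}$.
Let $l_i=\min(\operatorname{mult}\alpha,\ \operatorname{mult}\beta-\epsilon_i)$.
Then $\theta_{i+1}=w^{-l_i}\theta_i$ has the regular coefficients $\alpha/w^{l_i}$ and $\beta/w^{l_i+\epsilon_i}$.

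If one of $\alpha,\beta$ is zero, the other is a unit and the inequality reads $0\ge0$.
Otherwise consider the divisors $\div\alpha-l_iE_i$ and $\div\beta-(l_i+\epsilon_i)E_i$ near $E_i$.
They are effective and have no common component. By the projection formula, their intersection numbers at the
points of $E_i$ add up to $\zeta(\theta_i)-l_i(l_i+\epsilon_i)$. One of these numbers is $\zeta(\theta_{i+1})$.
\end{proof}

\begin{lemma}\label{numerical}
In the situation of \ref{blocks}, suppose that $P_{r+1}$ is free, and put $\nu_i=\mu_i/\mu_0$.
For all integers $l_1,\dots,l_r$ and every integer $j\ge1$,
\[
\sum_{i=1}^r l_i(l_i+\epsilon_i)\ \ge\ 2j\sum_{i=1}^r l_i\nu_i-j(j-1)\sum_{i=1}^r\nu_i^2-(j-1).
\]
\end{lemma}

\begin{proof}
Let $\tau_i=l_i(l_i+\epsilon_i)-2jl_i\nu_i+j(j-1)\nu_i^2$. Treating the cases $l_i\le0$ and $l_i\ge1$ separately, we see that
\begin{equation}\label{termwise}
2j\nu_i\le1+\epsilon_i\ \Longrightarrow\ \tau_i\ge0 .
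\end{equation}
If $j=1$, this applies to every $i$ by the last sentence of \ref{blocks}, and we are done.
For $j\ge2$ it is enough to show that $\sum\tau_i\ge-1/4$.

The interval $[1,r]$ is a union of blocks. Put $\omega_i=l_i-j\nu_i$. For a block $[b,e]$, \eqref{euclid} gives
\[
\sum_{i=b}^e\tau_i=\sum_{i=b}^e\omega_i^2+l_b-j\nu_{b-1}\nu_b\ \ge\ (\omega_b^2+\omega_b)+j\nu_b(1-\nu_{b-1}).
\]
Here $\omega_b^2+\omega_b\ge-1/4$, and either $\nu_{b-1}=1$ or $\nu_{b-1}\le1/2$.
The sum over the block is nonnegative in each of the following cases:
\begin{itemize}
\item $\nu_b=1$, because $\omega_b$ is then an integer;
\item $\nu_{b-1}\le1/2$ and $j\nu_b\ge1/2$, because the last term is then at least $1/4$;
\item $j\nu_b<1/2$, by \eqref{termwise}.
\end{itemize}
Any other block has $\nu_{b-1}=1>\nu_b$. There is at most one such block, and it contributes at least $-1/4$.
\end{proof}

\section{Proofs}

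\begin{proof}[Proof of \ref{finite}]
Swan conductors are nonnegative, so \ref{euler} gives
\[
\rho g\le\sum_\lambda\delta_\lambda\le2g+t-1-\sum_\lambda(n_\lambda-1).
\]
This is the stated inequality. It shows that $\rho\le t+1$ if $g>0$.
If (a) holds then \ref{model} applies, so $g=0$ and (b) holds.
Clearly (b) implies (a), and (b) is equivalent to (c) by \cite[1.5]{Dai13}.
\end{proof}

For the rest of the paper, $\Char\bk=p>0$.

\begin{proposition}\label{linerational}
If $F$ is a line, then almost all $F-\lambda$ are polynomial curves.
\end{proposition}

\begin{proof}
Take the model of \ref{oneplace}. Almost every fiber meets $\Delta$ in one point and is unibranch there, by \ref{model}.
So we only have to show that $g=0$.

We have $t=1$. Also $\delta_0=2g$, because $S_0=C$ is universally homeomorphic to $\proj^1$.
So all the other terms on the right of \ref{euler}(c) vanish. Thus $\Hcal$ is lisse on $\Gm=\proj^1\setminus\{0,\infty\}$,
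and tame at $0$ and $\infty$. The tame fundamental group of $\Gm$ is procyclic, and the inertia group at $0$ maps onto it.
By Grothendieck's monodromy theorem \cite[\S1]{Ill}, an open subgroup of this inertia group acts unipotently
on $H^1(S_{\bar\eta})$.

Suppose that $g>0$. Then, for some $N$ prime to $p$, the pullback of $\Hcal$ by
$\Gm\to\proj^1$, $s\mapsto s^N$, has a nonzero global section.
Let $S^\circ=S\times_{\proj^1}\Gm$. This is a nonsingular surface with function field $K(s)$, where $s^N=F$.
Since $b_1(\Gm)=1$ and $b_2(\Gm)=0$, the Leray spectral sequence gives $b_1(S^\circ)\ge2$.

Complete $S^\circ\to\Gm$ to a fibration $S'\to\proj^1$, with $S'$ nonsingular and projective.
By \ref{kummer}, all components of $S'_0$ are rational, so the Albanese map of $S'$ contracts them.
The pullback of an ample divisor by that map therefore has degree zero on all fibers.
So the Albanese map factors through $\proj^1$ and is constant, whence $H^1(S')=0$.
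By the Gysin sequence, $H^1(S^\circ)$ is then the space of cohomologically trivial $\Ql$-divisors supported on
$S'_0\cup S'_\infty$. By Zariski's lemma on the intersection form of a fiber, this space is spanned by $S'_0-S'_\infty$.
So $b_1(S^\circ)=1$, a contradiction.
\end{proof}

For $F\in A\setminus A^p$, the $\bk$-derivations of $A$ which kill $F$ are the multiples of
\[
\partial_F=(F_y\,\partial_x-F_x\,\partial_y)/\gcd(F_x,F_y).
\]
Up to a factor in $\bk^*$, this derivation does not depend on the coordinate system $(x,y)$.

\begin{proposition}\label{normalform}
Suppose that almost all $F-\lambda$ are polynomial curves.
\begin{enumerate}
\item[(a)] If $F$ is not a variable, there are a coordinate system $(x,y)$ and coprime integers $2\le n<a$
with the following properties, for the grading $\deg x=n$, $\deg y=a$. The leading form of $F$ is $c_0(y^n-cx^a)^D$,
with $c_0,c\in\bk^*$ and $D\ge1$, and
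\[
\partial_F=\kappa\,\partial_x+Q\,\partial_y\qquad\text{with }\kappa\in\bk,\ Q\in\bk[x],\ \deg Q<a.
\]
\item[(b)] In all cases, $F\in\bk[x^p,y]$ for some coordinate system $(x,y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $F$ is not a variable.

\emph{Step 1: the coordinates.}
Choose $(x,y)$ with $\deg_xF+\deg_yF$ minimal. Both terms are positive.
If $F-\lambda$ is a polynomial curve, with normalization $T\mapsto(x(T),y(T))$, then $\deg_Tx=\deg_yF$ and
$\deg_Ty=\deg_xF$. If one of these degrees divided the other, a triangular automorphism would lower their sum.
So $\deg_Tx=nD$ and $\deg_Ty=aD$, where $n,a$ are coprime and, after a possible exchange, $2\le n<a$. Put $M=na$.

Let $C$ be the closure of $V(F-\lambda)$ in the weighted projective plane $\proj(n,a,1)$, and let $E_0$ be the curve at infinity.
The parametrization shows that $C$ meets $E_0$ in a single point $P_1=(x_0:y_0:0)$, and that $x_0y_0\ne0$.
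Hence the leading form of $F$ is $c_0(y^n-cx^a)^D$, and $P_1$ does not depend on $\lambda$.
The point $P_1$ lies in the nonsingular chart $\Spec\bk[u_0,\xi^{\pm1}]$, where $\xi=y^n/x^a$ and $u_0$ is a Laurent monomial
of degree $-1$. In this chart $E_0=\{u_0=0\}$. So \ref{blocks} applies, with $\mu_0=D$.

\emph{Step 2: the choice of $\lambda$.}
Write $\partial=\partial_F=U\partial_x+V\partial_y$.
Almost all members of the pencil are unibranch at $P_1$. So, for general $\lambda$, the base points of the pencil are the
first points $P_1,\dots,P_r$ of the sequence in \ref{blocks}.
Once these are blown up, distinct general members are disjoint. Therefore
$\sum_{i=1}^r\mu_i^2=(DM)^2/M$, that is,
\begin{equation}\label{selfint}
\sum_{i=1}^r\nu_i^2=M,
\end{equation}
and distinct general values of $\lambda$ give distinct points $P_{r+1}\in E_r$.
The saturated subsheaf defined by $\partial$, in the sheaf of vector fields tangent to the boundary, is a subbundle outside
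a finite set. We fix a general $\lambda$ such that $P_{r+1}$ is free and outside this set,
and such that $V(F-\lambda)$ contains no common zero of $U$ and $V$.

As $\partial F=0$, $\partial$ induces a nonzero derivation $J^{-1}\,d/dT$ of $\bk(C)=\bk(T)$.
On $C$ we have $x'(T)=JU$ and $y'(T)=JV$, and $U,V$ generate the unit ideal of $\bk[T]$. So $J\in\bk[T]$.
Consequently
\begin{equation}\label{lowers}
\partial h/h\ \text{ vanishes at $T=\infty$, for every $h\in\bk(C)^*$.}
\end{equation}

\emph{Step 3: the number $\phi=\max(\deg U-n,\ \deg V-a)$ is at most $0$.}
Suppose that $\phi\ge1$. Then $UV\neq0$, because $U$ and $V$ are coprime.
The fields $x\partial_x$, $y\partial_y$ form a basis of $\Theta_1$, in which $\theta_1=u_0^\phi\,\partial$ has the
coefficients $u_0^\phi U/x$ and $u_0^\phi V/y$. These are local equations of the curves obtained by homogenizing
$U$ and $V$ to the degrees $\phi+n$ and $\phi+a$. The two curves have no common component,
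so B\'ezout's theorem in $\proj(n,a,1)$ gives $\zeta(\theta_1)\le(\phi+n)(\phi+a)/M$.
Applying \ref{fields} $r$ times, we get $\partial=u_0^{-\phi}u_1^{l_1}\cdots u_r^{l_r}\,\theta_{r+1}$ and
\begin{equation}\label{upper}
\sum_{i=1}^r l_i(l_i+\epsilon_i)\le\frac{(\phi+n)(\phi+a)}{M}.
\end{equation}
Since $\zeta(\theta_{r+1})$ is finite, it is $0$ by the choice of $\lambda$.
Let $(u_r,w)$ be parameters at $P_{r+1}$. Then $\theta_{r+1}(h)/h$ is a unit at $P_{r+1}$ for $h=u_r$ or for $h=1+w$.
For this $h$ we have $\ord_C(\partial h/h)=-\phi D+\sum l_i\mu_i$, so \eqref{lowers} gives
\begin{equation}\label{lower}
\sum_{i=1}^r l_i\nu_i>\phi .
\end{equation}

Write $\phi=jM-m$ with $j\ge1$ and $0\le m\le M-1$. By \ref{numerical}, \eqref{selfint}, \eqref{upper} and \eqref{lower},
\[
\frac{(\phi+n)(\phi+a)}{M}>2j\phi-j(j-1)M-(j-1).
\]
Put $L=M-n-a$, so that $L\ge1$. After expansion, the inequality becomes
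\[
\frac{(n-m)(a-m)}{M}>jL-(j-1)\ge L .
\]
The left side is a convex function of $m$. Its values at $m=0$ and $m=M-1$ are $1$ and $L-(L-1)/M$,
and neither exceeds $L$. This contradiction shows that $\phi\le0$.

\emph{Step 4: conclusion.}
We now have $U=\kappa+\kappa_1x$ and $V=Q(x)+\kappa_2y$, with $\kappa,\kappa_1,\kappa_2\in\bk$ and $\deg Q<a$.
Taking $h=x$ and $h=y$ in \eqref{lowers} gives $\kappa_1=\kappa_2=0$. This proves (a).

If $\kappa=0$ then $F_y=0$, and (b) follows on exchanging $x$ and $y$.
Otherwise we may assume that $\kappa=1$. Then $F_x=-QF_y$, so $F_y\ne0$.
The derivation $\partial^p=Q^{(p-1)}(x)\,\partial_y$ kills $F$, so the derivative $Q^{(p-1)}$ is zero.
Thus no exponent occurring in $Q$ is congruent to $-1$ modulo $p$, and $Q=\Gamma'$ for some $\Gamma\in\bk[x]$.
In the coordinate system $(x,y-\Gamma)$ we have $\partial=\partial_x$. Hence $F\in\bk[x^p,y-\Gamma]$.
\end{proof}

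\begin{proof}[Proof of \ref{tower}]
We use induction on $[K:\Frac B]$. If this degree is $1$, then $B=A$ because $B$ is normal.
Otherwise it suffices to find a coordinate system with $B\subseteq\bk[x^p,y]$.
If $B\subseteq A^p$, any one will do. If not, write $B=\bk[F,G]$ with $F\notin A^p$.
By \ref{pencils} and \ref{normalform}(b), we may assume that $F_x=0$, and then $F_y\ne0$.
As $K/\bk(F,G)$ is inseparable, $F_xG_y-F_yG_x=0$. So $G_x=0$, and $B\subseteq\bk[x^p,y]$.
\end{proof}

One more lemma is needed to carry nonsingularity from one fiber to the others.

\begin{lemma}\label{variables}
Let $F$ be as in \ref{normalform} and let $Z$ be a variable of $A$.
If $\partial_FZ$ has no zero on $V(F)$, then $\partial_FZ\in\bk^*$.
\end{lemma}

\begin{proof}
Write $\partial=\partial_F$. If $F$ is not a variable, use the coordinates and the grading of \ref{normalform}(a),
and call a nonzero element of $A$ \emph{monic} if its leading form is a scalar multiple of a monomial.
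If $F$ is a variable, take $x=F$, $\deg x=0$, $\deg y=1$ and $\partial=\partial_y$,
and call a nonzero element monic if its leading form is a scalar multiple of a power of $y$.
In both cases, products of monic elements are monic, and a nonconstant monic element $h$ has a zero on $V(F)$.
The last assertion is clear in the second case. In the first it follows from B\'ezout's theorem, because the closures of $V(h)$ and $V(F)$
in $\proj(n,a,1)$ do not meet at infinity. So it is enough to show that $\partial Z$ is zero or monic.

The automorphism group of $A$ is generated by the affine and triangular automorphisms \cite{vdK}.
So there is a sequence $x=z_0,z_1,\dots,z_m$ with $A=\bk[z_{i-1},z_i]$ for $1\le i\le m$ and $\bk[z_m]=\bk[Z]$.
Choose it with $m$ minimal. If $m=0$ then $\partial Z\in\bk$. Otherwise
\[
z_1=\gamma_0y+\psi_0(x),\qquad z_{i+1}=\gamma_iz_{i-1}+\psi_i(z_i)\quad(1\le i<m),
\]
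where $\gamma_i\in\bk^*$ and the $\psi_i$ are polynomials in one variable.
For $i\ge1$, $\psi_i$ has degree at least $2$, since otherwise the sequence could be shortened.
It follows that $z_1,\dots,z_m$ are monic, that $\deg z_0<\dots<\deg z_m$, and that $\deg z_{i+1}=\deg\psi_i(z_i)$ for $i\ge1$.

Let $W_i$ be the $\bk$-span of $\partial z_{i-1}$ and $\partial z_i$.
We claim that the nonzero elements of $W_i$ are monic, and that the degrees of any two of them differ by less than $\deg z_i$.
If $F$ is a variable then $W_1=\bk$. If not, \ref{normalform}(a) shows that $W_1$ consists of elements of $\bk[x]$
of degree less than $\deg z_1$. So the claim holds for $i=1$. Assume it for some $i<m$, and consider
\[
\partial z_{i+1}=\gamma_i\,\partial z_{i-1}+\psi_i'(z_i)\,\partial z_i .
\]
If $\psi_i'$ is constant or $\partial z_i=0$, then $W_{i+1}=W_i$.
Otherwise the second term has larger degree than the first. So $\partial z_{i+1}$ is monic, and
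\[
0<\deg\partial z_{i+1}-\deg\partial z_i=\deg\psi_i'(z_i)<\deg z_{i+1}.
\]
In both cases the claim holds for $i+1$. Since $\partial Z\in W_m$, the lemma follows.
\end{proof}

\begin{proof}[Proof of \ref{translates} and \ref{classification}]
Let $\mathcal L$ be the smallest set described in \ref{classification}(b).
Suppose that $\Phi$ is a line and $\Phi_Y\in\bk^*$. The curve $\Phi(X^p,Y)=0$ is nonsingular, and it maps onto $V(\Phi)\cong\aff^1$
by a finite universal homeomorphism. So it has genus zero and one place at infinity, and is a line.
Hence $\mathcal L$ consists of lines.

Conversely, let $F$ be a line. By \ref{linerational} and \ref{pencils}, there is $G\in A$ such that $A$ is
purely inseparable over $\bk[F,G]$. Let $[K:\bk(F,G)]=p^m$. We show by induction on $m$ that
\ref{classification}(a) holds, that $A^{p^m}[F]=\bk[F,G]$, and that $F$, written in any coordinate system, belongs to $\mathcal L$.
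If $m=0$ then $F$ is a variable and all this is clear.

Let $m>0$. As in the proof of \ref{tower}, there is a coordinate system with $\bk[F,G]\subseteq A_1=\bk[x^p,y]$.
The ring $A/FA=\kk1$ is free of finite rank over $A_1/FA_1$. So $A_1/FA_1$ is normal and rational, with one place at infinity.
That is, $F$ is a line in $A_1$, and the inductive hypothesis applies to it.

Write $F=\Phi(X,Y)$, where $X=x^p$ and $Y=y$. By induction, $\Phi$ is the sum of a variable of $A_1$ and a $p$-th power in $A_1$.
So $\Phi_X$ and $\Phi_Y$ are coprime, and we may take $\partial_\Phi=\Phi_Y\partial_X-\Phi_X\partial_Y$.
Since $F_x=0$ and $\Spec A/FA$ is nonsingular, $F_y$ has no zero on this curve.
Equivalently, $\partial_\Phi X=\Phi_Y$ has no zero on $V(\Phi)$.
By \ref{linerational} and \ref{variables}, applied in $A_1$, we get $\Phi_Y\in\bk^*$.

As $\Phi\in\mathcal L$, it follows that $F\in\mathcal L$. After rescaling $y$ we have $F_x=0$ and $F_y=1$, so $F=y+H^p$ with $H\in A$.
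Then $A^p[F]=A_1$, and $A^{p^m}[F]=A_1^{p^{m-1}}[F]=\bk[F,G]$. This completes the induction.

We have proved \ref{classification}, and that \ref{translates}(a) implies \ref{translates}(c).
By Ganong's theorem quoted after \ref{translates}, (c) implies (b), and (b) obviously implies (a).
\end{proof}

\begin{proof}[Proof of \ref{degrees}]
Write $d_1=nD$ and $d_2=aD$ with $\gcd(n,a)=1$. Let $F\in A=\bk[x,y]$ be the line parametrized by $(x(T),y(T))$.
As in Step~1 of the proof of \ref{normalform}, its leading form for $\deg x=n$, $\deg y=a$ is $c_0(y^n-cx^a)^D$.
Let $s^{Dna}=F$, and extend the valuation $-\deg$ to a valuation $v$ of $K(s)$. Then $v(s)=-1$.

By \ref{translates}, $K(s)$ is purely inseparable over $\bk(s,G)$ for some $G$.
The restriction of $v$ to $\bk(s,G)$ is divisorial, and its center on $\proj^1\times\proj^1$ is contained in the line $s=\infty$.
So its residue field is rational. The residue field of $v$ is a finite purely inseparable extension of that field,
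so it is rational too.

The residues $\bar x$, $\bar y$ of $x/s^n$, $y/s^a$ satisfy $\bar y^n-c\bar x^a=c'$ for some $c'\in\bk^*$,
and $\bar y^n/\bar x^a\notin\bk$. Let $n'$, $a'$ be the prime-to-$p$ parts of $n$, $a$.
The curve $Y^{n'}-cX^{a'}=c'$, which has genus $(n'-1)(a'-1)/2$, is then dominated by a rational curve.
So $n'=1$ or $a'=1$.
\end{proof}

\end{document}
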